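\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}

\title{A proof of the Chen--Lih--Wu conjecture and its Ore-type extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A proper coloring is equitable if its classes differ in size by at most one. Chen, Lih and Wu conjectured in 1994 that, for $k\ge3$, a connected graph of maximum degree at most $k$ has an equitable $k$-coloring unless it is $K_{k+1}$, or $K_{k,k}$ with $k$ odd. Kierstead and Kostochka conjectured more generally that a graph with $d(x)+d(y)\le 2k$ on every edge has an equitable $k$-coloring unless it contains $K_{k+1}$, or $K_{m,2k-m}$ with $m$ odd. Cheng, Li, Sun and Wang recently confirmed both statements for large graphs when $k$ is linear in the number of vertices. We prove both conjectures in full.
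\end{abstract}

\section{Introduction}

All graphs are finite and simple. A proper $k$-coloring is \emph{equitable} if any two of its $k$ classes differ in size by at most one. Every graph $G$ has a proper coloring with $\Delta(G)+1$ colors, and Brooks' theorem \cite{Brooks} saves one color for connected graphs other than complete graphs and odd cycles.

Hajnal and Szemer\'edi \cite{HS} proved the equitable version of the first statement: if $\Delta(G)<k$, then $G$ has an equitable $k$-coloring. Shorter proofs were found by Kierstead and Kostochka \cite{KKshort} and very recently by DeBiasio \cite{DeB}. Meyer \cite{Meyer} proposed an equitable version of Brooks' theorem, which Chen, Lih and Wu sharpened as follows.

\begin{conj}[\cite{CLW}]\label{CLW}
A connected graph $G$ with $\Delta(G)\le k$ has an equitable $k$-coloring, unless $G=K_{k+1}$, or $k=2$ and $G$ is an odd cycle, or $k$ is odd and $G=K_{k,k}$.
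\end{conj}

This was known for $k\le 3$ \cite{CLW}, for $k=4$ \cite{KK4}, for $k\ge |G|/4$ \cite{KK15}, for bipartite graphs \cite{LW}, and for several sparse classes; see the survey \cite{KKX}.

Let $\theta(G)$ be the maximum of $d(x)+d(y)$ over the edges $xy$ of $G$. Kierstead and Kostochka \cite{KKore} showed that $\theta(G)<2k$ already guarantees an equitable $k$-coloring, and they predicted what happens in the case of equality.

\begin{conj}[\cite{KKore}]\label{KK}
If $k\ge3$, $\theta(G)\le 2k$ and $G$ has no equitable $k$-coloring, then $G$ contains $K_{k+1}$, or $K_{m,2k-m}$ for some odd $m$.
\end{conj}

The closest earlier result is due to Cheng, Li, Sun and Wang \cite{CLSW}. Using regularity and absorption, they proved Conjecture~\ref{KK} for $n$-vertex graphs with $k\ge\gamma n$ and $n\ge n_0(\gamma)$, for each fixed $\gamma>0$. They asked about the range $k=o(n)$. We remove both restrictions.

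\begin{theorem}\label{main}
Let $k\ge 3$, and let $G$ be a graph with $d(x)+d(y)\le 2k$ for every edge $xy$. If $G$ contains neither $K_{k+1}$ nor $K_{m,2k-m}$ with $m$ odd, then $G$ has an equitable $k$-coloring.
\end{theorem}

Each excluded subgraph can occur only as a component, and $K_{m,2k-m}$ has maximum degree at most $k$ only when $m=k$. Since the cases $k\le2$ are elementary, we obtain the following.

\begin{corollary}
The Chen--Lih--Wu conjecture is true for every $k$.
\end{corollary}

\subsection{Reformulation of Theorem \ref{main}}

Let $r\ge1$. The \emph{hard $r$-obstructions} are $K_{r+1}$ and, when $r=2$, the odd cycles. For $r\ge 2$, the \emph{soft $r$-obstructions} are the graphs $K_{m,2r-m}$ with $m$ odd.

\begin{fact}\label{obs}
If $\theta(F)\le 2r$, then every $r$-obstruction in $F$ is a component of $F$, and $F$ is $r$-colorable unless it contains a hard one.
\end{fact}

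Indeed, every edge of an obstruction has degree sum $2r$. Also, a minimal subgraph of $F$ that is not $r$-colorable has minimum degree at least $r$. It is therefore $r$-regular, and Brooks' theorem applies.

Let $E(k)$ be the statement that every graph with $\theta\le 2k$ and no $k$-obstruction has an equitable $k$-coloring. We prove $E(k)$ for all $k\ge1$. Call a proper coloring \emph{$t$-full} if each class has at least $t$ vertices.

\begin{theorem}\label{aug}
Let $k,s\ge1$. Let $G$ be a graph with $|G|\ge ks$, $\theta(G)\le2k$ and no $k$-obstruction. If $G$ has a proper $k$-coloring with one class of size $s-1$ and all others of size at least $s$, then $G$ has an $s$-full $k$-coloring.
\end{theorem}

For each $k$, Theorem~\ref{aug} implies $E(k)$. To see this, add a disjoint clique on fewer than $k$ vertices so that $k$ divides $|G|$. By Fact~\ref{obs}, $G$ is $k$-colorable. Take a coloring whose smallest class size $s-1$ is as large as possible, and then with the number $j$ of smallest classes as small as possible. If it is not equitable, then $|G|\ge ks$. Add a disjoint $K_{j-1}$, with one vertex in each smallest class but one, and apply Theorem~\ref{aug}. Deleting the new clique leaves an $(s-1)$-full coloring with fewer than $j$ classes of size $s-1$, a contradiction.

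\subsection{Sketch of the proof of Theorem \ref{aug}}

We start from the framework of Kierstead and Kostochka \cite{KKshort,KKore}, which goes back to \cite{HS}. Take as many classes as possible from which a chain of single-vertex moves leads to the deficient class. The remaining vertices form a set $B$ that is too large for the remaining $b$ colors, and induction applies to $B$. One then studies vertices of $B$ with a unique neighbor in some class. The single swap of Lemma~\ref{swap}, and the use of a smallest group of classes cut off by one class, are adapted from \cite{KKore}; see also \cite{KKX}. When $\theta=2k$ the counting in those papers falls short, and we add two ingredients.

\medskip\noindent\textbf{Peeling.}
We replace single swaps by exchanges between a class and an independent subset of $B$. Suppose that we repeatedly match a vertex of this subset to its only unmatched neighbor in the class. We show that this process never leaves a vertex without a partner and never reaches a vertex that can be moved to another class. Part of the proof walks from one obstruction to the next, in the spirit of Catlin \cite{Catlin} and of Bollob\'as and Manvel \cite{BM}.

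\medskip\noindent\textbf{Counting.}
We fix one class $W$ and compare it with many independent sets. These are the color classes of $B$, together with sets obtained by exchanging part of $B$ with other classes. On average these sets are larger than $W$. This contradicts the peeling lemma, except in one case of equality, which produces two vertices of $W$ with $2b+1$ common neighbors in $B$. From this pair we obtain either the desired coloring or a soft obstruction.

\subsection{Organization}

Section~\ref{s2} contains preliminaries. In Section~\ref{s3} we state the peeling lemma and the twin lemma and deduce Theorem~\ref{aug}. These lemmas are proved in Sections~\ref{s4} and~\ref{s5}. Section~\ref{s6} contains concluding remarks.

\section{Notation and Preliminaries}\label{s2}

\subsection{Notation}

From now on, $(G,k,s)$ is a counterexample to Theorem~\ref{aug} with $k$ minimum. Thus $E(r)$ holds for all $r<k$. \emph{Full} means $s$-full.

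The symbols $N(v)$ and $d(v)$ refer to $G$. We write $d(v,S)=|N(v)\cap S|$, and $e(S,T)$ for the number of edges between disjoint sets $S$ and $T$. We abbreviate $S\cup\{v\}$ and $S\setminus\{v\}$ to $S+v$ and $S-v$, and identify a vertex set with the subgraph it induces. A vertex is \emph{low}, \emph{normal} or \emph{high} if its degree is less than, equal to or greater than $k$. All neighbors of a high vertex are low.

\subsection{Preliminaries}

\begin{lemma}\label{ind}
Let $1\le r<k$ and $t\ge 0$. Let $F$ be an $r$-colorable graph with $\theta(F)\le 2r$ and $|F|\ge rt$. If $F$ has no $t$-full $r$-coloring, then $r\ge2$, $F$ contains a soft $r$-obstruction, every component of $F$ has order divisible by $r$, and $|F|=rt$.
\end{lemma}

\begin{proof}
Equitable colorings of disjoint graphs can be combined by permuting colors. So by $E(r)$, $F$ contains a soft obstruction, and $r\ge2$. A soft obstruction has a coloring with class sizes $1,2,\dots,2,3$. If $C$ is equitably colored and $r\nmid |C|$, we can add a soft obstruction to $C$ equitably: put its class of size $1$ on a largest class of $C$ and its class of size $3$ on a smallest one. The order is still not divisible by $r$, so this can be repeated. Hence every component of $F$ has order divisible by $r$.

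The same argument shows that $F$ together with one isolated vertex is equitably colorable. If $|F|>rt$, then $|F|\ge r(t+1)$, and deleting that vertex leaves a $t$-full coloring.
\end{proof}

The next lemma is a variant of the Caro--Wei argument.

\begin{lemma}\label{random}
Let $F$ be $r$-colorable. There is a random set $Y$, always a class of some proper $r$-coloring of $F$, such that $\mathbb P(y\in Y)\ge\max\{1/r,\,1/(d_F(y)+1)\}$ for every vertex $y$.
\end{lemma}

\begin{proof}
Fix a proper coloring, pick one of its classes uniformly, and extend it greedily to a maximal independent set in a uniformly random order. The bound $1/r$ is clear. If $d=d_F(y)<r$, at least $r-1-d$ classes contain neither $y$ nor a neighbor of $y$. So $\mathbb P(y\in Y)\ge \frac1r+\frac{r-1-d}{r(d+1)}=\frac1{d+1}$.
\end{proof}

\subsection{Positions}

A vertex $v$ is \emph{movable to} a set $V$ if $v\notin V$ and $d(v,V)=0$.

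\begin{definition}
Let $\cA$ be a family of disjoint independent sets, called \emph{classes}. Suppose that one class, the \emph{root}, has size $s-1$, and all others have size $s$. Draw an arc $V\to V'$ if some vertex of $V$ is movable to $V'$. We call $\cA$ a \emph{system} if every class has a directed path to the root.

A \emph{tree} of $\cA$ assigns to each non-root class a \emph{parent} class and a \emph{witness}, that is, one of its vertices that is movable to the parent. Following parents must always lead to the root. The \emph{guards} of a class are the witnesses of its children. A class without children is a \emph{leaf}.
\end{definition}

For a system $\cA$, write $A=\bigcup\cA$ and $B=V(G)\setminus A$. A vertex of $A$ is \emph{movable} if it is movable to some class. To \emph{push from $V$} is to move each witness on the tree path from $V$ to the root into its parent class. Thus, if $y\in B$ is movable to a class, then $A+y$ splits into $|\cA|$ independent sets of size $s$.

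Let $a$ be the largest size of a system for which $B$ has a full $(k-|\cA|)$-coloring. The class of size $s-1$ in Theorem~\ref{aug} forms such a system by itself. Put $b=k-a$. Then $1\le b<k$, and every system with $a$ classes satisfies
\[
|B|\ge bs+1 .
\]
Colorings and obstructions inside $B$ always refer to $b$ colors.

\begin{definition}
A \emph{position} is a system with $a$ classes in which every vertex of $B$ has a neighbor in every class. It is \emph{legal} if $B$ is $b$-colorable. A vertex $y\in B$ is \emph{free} if $B-y$ has a full coloring. Given a tree, $y$ is \emph{open} to a class $V$ if $d(y,V)=1$ and $y$ is adjacent to no guard of $V$.
\end{definition}

\begin{fact}\label{basic}
Let $\cA$ be a system with $a$ classes.
\begin{enumerate}[label=\rm(\roman*)]
\item If $B$ has a full coloring, then $\cA$ is a legal position.
\item If $y$ is free, then $A+y$ does not split into $a$ independent sets of size $s$. In particular, $y$ has a neighbor in every class, and no witness is the only neighbor of $y$ in its class.
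\item If $\cA$ is a position, then $\theta(G[B])\le 2b$. Each vertex of an obstruction in $B$ has exactly one neighbor in every class, and is normal if the obstruction is hard. If $\cA$ is legal, then $B$ has a full coloring.
\end{enumerate}
\end{fact}

\begin{proof}
For (i), suppose that $y\in B$ is movable to a class, and let $Y$ be its color class in $B$. If $|Y|>s$, moving $y$ and pushing gives a full coloring of $G$. If $|Y|=s$, adding $Y$ to $\cA$ contradicts the maximality of $a$. Part (ii) holds because $G$ has no full coloring. Part (iii) follows from $d(y,A)\ge a$ for $y\in B$ and from Lemma~\ref{ind}.
\end{proof}

\section{Proof of Theorem \ref{aug}}\label{s3}

\subsection{Peeling and exchanges}

\begin{definition}
Fix a position, a tree, a class $V$ and an independent set $J\subseteq B$. Start with $X=\emptyset$. While some $y\in J$ is adjacent to no guard of $V$ and has exactly one neighbor $x$ in $V\setminus X$, add $x$ to $X$. We say that $y$ is \emph{used} and $x$ is \emph{peeled}. Let $X_V(J)$ be the final set, and put
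\[
P_V(J)=\{y\in J: N(y)\cap V\subseteq X_V(J)\}.
\]
\end{definition}

The process never leaves a subset of $V$ from which no step is possible. So $X_V(J)$ does not depend on the order of the steps, and it is monotone in $J$. The used vertices are distinct and lie in $P_V(J)$, so $|P_V(J)|\ge|X_V(J)|$.

\begin{lemma}[Peeling lemma]\label{peel}
In a legal position, $X_V(J)$ contains no movable vertex and $|P_V(J)|=|X_V(J)|$.
\end{lemma}

Thus $P_V(J)$ is exactly the set of used vertices. To \emph{exchange $J$ with $V$} is to move $P_V(J)$ into $V$ and $X_V(J)$ into $B$. Classes keep their names under exchanges.

\begin{corollary}\label{exch}
Consider a legal position with a tree. Write $X=X_V(J)$ and $P=P_V(J)$.
\begin{enumerate}[label=\rm(\alph*)]
\item Every $z\in B\setminus P$ with no neighbor in $P$ has a neighbor in $V\setminus X$.
\item If $y\in B$ is adjacent to the witness of a class, then $y$ has at least two neighbors in that class or in one of its descendants.
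\item Exchanging $J$ with $V$ gives a position with the same tree. This position is legal if no vertex of $X$ is normal. It is also legal if $J$ lies in a class $Y$ of a proper $b$-coloring of $B$ and contains all normal $y\in Y$ with $d(y,V)\ge2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Lemma~\ref{peel} to $P+z$. For (b), among the given class and its descendants, take a class $V_1$ farthest from the root whose witness is adjacent to $y$. Then $y$ is adjacent to no guard of $V_1$. If $d(y,V_1)=1$, then $\{y\}$ peels a movable vertex.

For (c), no witness lies in $X$, and no guard of $V$ has a neighbor in $P$. So the tree survives. The result is a position by (a) and because the vertices of $X$ are not movable.

A hard obstruction $H$ in the new set $B$ must meet $X$, and its vertices are normal. This proves the first criterion. For the second, give $X$ the color of $Y$. Then $H$ has a monochromatic edge $xy$ with $x\in X$ and $y\in Y\setminus P$. By Fact~\ref{basic}(iii), $y$ is normal and has exactly one neighbor in $V\setminus X$ and in each class other than $V$. Hence $y\in J$, and by (b) it is adjacent to no guard of $V$. The peeling could therefore have continued, a contradiction.
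\end{proof}

\subsection{Ends and twins}

\begin{definition}
An \emph{end} of a position is a pair $(\cD,U)$ in which $\cD$ is a nonempty set of non-root classes, $\cA\setminus\cD$ is a system containing $U$, and every arc leaving $\cD$ goes to $U$. Classes outside $\cD\cup\{U\}$ are \emph{outer}. A vertex in a class of $\cD$ is \emph{good} if it is movable to $U$. A vertex $y\in B$ is \emph{tight} if it has no neighbor in $B$, exactly two in each class of $\cD$, and exactly one in each other class.
\end{definition}

If $a\ge2$, the non-root classes together with the root form an end. Let $c$ be the least value of $|\cD|$ over all ends of all legal positions. A \emph{minimal position} is a legal position together with an end having $|\cD|=c$. It has $a-c-1$ outer classes and at least one good vertex.

\begin{lemma}\label{ends}
In a minimal position, each $W\in\cD$ is a leaf of some tree. If $W$ contains a good vertex, then every class of $\cD$ has a directed path to $W$ inside $\cD$.
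\end{lemma}

\begin{proof}
Let $\cD'$ consist of the classes other than $W$ all of whose paths to the root meet $W$. Then $\cD'\subseteq\cD-W$, and if $\cD'\neq\emptyset$, then $(\cD',W)$ is a smaller end. Similarly, suppose that $W$ contains a good vertex, and let $\cD''$ consist of the classes of $\cD$ with no path to $W$ inside $\cD$. If $\cD''\ne\emptyset$, then $(\cD'',U)$ is a smaller end.
\end{proof}

Fix a minimal position, a good vertex $w_0$ in a class $W$, and a tree of the system $\cA\setminus\cD$. A \emph{move} is an exchange with a legal result, of one of the following kinds.
\begin{itemize}
\item An exchange with a class $V\in\cD$, using a tree in which $V$ is a leaf.
\item An exchange with $U$, using an extension of the fixed tree in which $W$ is the only child of $U$ in $\cD$ and has witness $w_0$.
\end{itemize}
Such trees exist by Lemma~\ref{ends}. After a move, $(\cD,U)$ is still an end, the fixed tree is still valid, and $w_0\in W$ is still good. So the new position is minimal, and moves can be repeated.

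\begin{lemma}[Twin lemma]\label{twin}
We have $a\ge2$. For every minimal position and every good vertex $w_0\in W$, some sequence of moves leads to a position in which $w_0$ and another vertex of $W$ have $2b+1$ common neighbors that are tight.
\end{lemma}

\subsection{Completing the proof}

\begin{proof}[\bf Proof of Theorem \ref{aug}]
Take a position given by Lemma~\ref{twin}. Let $w_0,w_0'\in W$ be the two vertices, and let $L$ be their $2b+1$ tight common neighbors. Each $y\in L$ is free by Lemma~\ref{ind}, since $B-y$ has an isolated vertex. As $d(y)=a+c$, every neighbor of $y$ has degree at most $2b+1+(a-c-1)$. So, apart from $L$, each of $w_0,w_0'$ has exactly one neighbor in each outer class and no other neighbors.

\medskip\noindent\textbf{Case 1.} There is an outer class $V$.

Fix a tree. The guards of $V$ lie outside the classes of $\cD$, so by Fact~\ref{basic}(ii) every $y\in L$ is open to $V$. Take a proper coloring of $B$ with a class $Y\supseteq L$. For $y\in L$, put
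\[
J_y=\{y\}\cup\{v\in Y:d(v,V)\ge2\}.
\]

The sets $X_V(J_y)$ are pairwise disjoint. Otherwise, let $x$ be the first vertex peeled by $J_y$ that lies in $X_V(J_{y'})$, where $y'\ne y$, and let $v$ be used in that step. Either $v=y$, or $v$ has a neighbor that was peeled earlier. In both cases $v\notin P_V(J_{y'})$. Peel $J_{y'}$ completely, and then perform the steps for $J_y$ that precede $v$. Now $v$ is unused and all its neighbors in $V$ are peeled. This contradicts Lemma~\ref{peel} for $J_y\cup J_{y'}$.

Choose $y\in L$ so that $w_0'$ has no neighbor in $X_V(J_y)$, and exchange $J_y$ with $V$. This gives a legal position with a new set $B'$. By Corollary~\ref{exch}(a), the $2b$ vertices of $L-y$ are isolated in $B'$. They are the only neighbors of $w_0'$ in $B'$.

We have $|B'\setminus L|\ge b(s-2)+1$. By Lemma~\ref{ind}, $B'\setminus L$ has an $(s-2)$-full coloring, and one of its classes has at least $s-1$ vertices. Add $w_0'$ to that class. Add two vertices of $L-y$ to each of the other $b-1$ classes and to $W-w_0-w_0'$. Finally, move $w_0$ into $U$ and push from $U$; this path avoids $\cD$. The result is a full coloring of $G$, a contradiction.

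\medskip\noindent\textbf{Case 2.} There is no outer class.

Now $U$ is the root and $k=b+c+1$. Let $T$ be the set of vertices of $G$ whose neighborhood is exactly $L$. Then $w_0,w_0'\in T$. We consider minimal positions in which $L$ consists of tight vertices; in these, $T\subseteq A$.

Suppose that $w\in T$ lies in a non-root class of such a position. Then $w$ is good, and we may apply Lemma~\ref{twin} to it. During the moves, no vertex of $L$ enters the root, because $w$ is a guard. So the vertices of $T$ outside the root stay movable, and those in the root are never peeled. This proves the following.
\begin{quote}
$(*)$ We can reach another such position in which the class of $w$ contains two vertices of $T$, without any vertex of $T$ leaving its class.
\end{quote}

Choose such a position in which as many non-root classes as possible contain two vertices of $T$. Suppose that some non-root class does not. By Lemma~\ref{ends}, there is an arc $V\to V'$ inside $\cD$ such that $V'$ contains two vertices $w,w'\in T$ and $V$ contains fewer. Let $v\in V$ be movable to $V'$.

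If $v$ is not adjacent to some $y\in L$, then the sets $V'-w-w'+v+y$, $\;V-v+w$ and $U+w'$ are independent and have size $s$. This contradicts the fact that $y$ is free. So $v$ is adjacent to all of $L$, and the degree bound gives $v\in T$. Applying $(*)$ to $v$ contradicts our choice.

Thus all $c$ non-root classes contain two vertices of $T$. Move one of these vertices, $w$, into the root, and declare its old class to be the new root. Every non-root class contains a vertex of $T$, so this is a system. By Fact~\ref{basic} it is a legal position. It is minimal, and $L$ still consists of tight vertices. Applying $(*)$ to $w$ shows that $|T|\ge 2c+1$. Hence $G$ contains $K_{2c+1,2b+1}$, a soft $k$-obstruction. This contradiction completes the proof.
\end{proof}

\section{Proof of Lemma \ref{peel}}\label{s4}

We begin with a single swap. The position need not be legal here.

\begin{lemma}\label{swap}
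In a position with a tree, let $y$ be free and open to $V$, and let $x$ be its neighbor in $V$. Then $x$ is not movable, and swapping $x$ and $y$ gives a position with the same tree. In particular, any other vertex of $B$ whose only neighbor in $V$ is $x$ is adjacent to $y$.
\end{lemma}

\begin{proof}
By Fact~\ref{basic}(ii), $x$ is not a witness. Suppose that $x$ is movable to $V'$. Move $y$ into $V$ and $x$ into $V'$, and push from $V'$. If a guard enters $V$, it is not adjacent to $y$. So $A+y$ splits into independent sets of size $s$, a contradiction.

Thus $x$ is not movable, and the swap gives a system $\cA'$ with the same tree. Put $B'=B-y+x$. Suppose that $\cA'$ is not a position. Then some $y'\in B-y$ has no neighbor in $V-x+y$, and $y'$ is adjacent to $x$. By Fact~\ref{basic}(i), $B'$ has no full coloring. Fix a full coloring of $B'-x=B-y$. Then $x$ has a neighbor of every color.

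Suppose that some color appears on exactly one neighbor $z$ of $x$. Putting $x$ in place of $z$ shows that $z$ is free for $\cA'$. So $z$ has a neighbor in each class of $\cA'$, and $z\ne y'$. If $x$ is high, then $z$ is low and has at most $b-1$ neighbors in $B'$. We can then color $z$ too, a contradiction. If $x$ is not high, then it has at most $b$ neighbors in $B-y$, hence one of each color. We could then have chosen $z=y'$, again a contradiction.

So $x$ has at least two neighbors of every color, and $d(x)\ge(2b+1)+(a-1)=2k-a$. All neighbors of $x$ therefore have degree at most $a$. It follows that $S=N(x)\cap B$ consists of $2b+1$ vertices, each isolated in $B$ and with exactly one neighbor in each class. It also follows that $x$ has exactly one neighbor in each class other than $V$. If $a=1$, then $S+x$ is $K_{1,2k-1}$, an obstruction. So $a\ge2$.

Let $v$ be the neighbor of $x$ in a class $V'\ne V$. Move $y$ into $V$ and $x$ into $V'$, and take $v$ out. By Fact~\ref{basic}(ii), $y$ is adjacent to no witness. If $v$ is a witness, then we can push from $V'$, starting with $v$, and thereby split $A+y$. So, as $V'$ was arbitrary, no neighbor of $x$ is a witness.

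The operation therefore gives a system with the same tree, in which $v$ is free. Thus $v$ has a neighbor in each of the $a$ classes, and none in $B-y$. Consequently $B-y+v$ has a full coloring. But the vertices of $S-y$ have no neighbor in $V-x+y$, contrary to Fact~\ref{basic}(i).
\end{proof}

We record one consequence.
\begin{quote}
$(\dagger)$ If the swap in Lemma~\ref{swap} gives an illegal position, then $x$ lies in a hard obstruction $H$, and all vertices of $H$ are free and open to $V$.
\end{quote}
Indeed, $B'-x$ is colorable, so $x$ lies in a hard obstruction $H$. Since $H$ is a vertex-transitive component, $B'-z\cong B'-x$ for all $z\in H$. So each $z\in H$ is free, and it is open by Fact~\ref{basic}(ii) and (iii).

\begin{proof}[\bf Proof of Lemma \ref{peel}]
We omit the subscript $V$. Call an independent set $J\subseteq B$ a \emph{trap} if $X(J)$ contains a movable vertex or $|P(J)|>|X(J)|$. A \emph{starter} is a vertex of $J$ that is open to $V$. Every trap has a starter.

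An inclusion-minimal trap $J$ has two further properties. First, $P(J)=J$, because $P(J)$ is itself a trap. Second, every non-movable $x\in X(J)$ has at least two neighbors in $J$. Indeed, if $y$ were the only one, then $X(J-y)=X(J)-x$ and $P(J-y)=P(J)-y$, so $J-y$ would be a trap.

A \emph{counterexample} is a position with an inclusion-minimal trap $J$, such that the position is legal or $J$ has a free starter. Suppose that one exists, and let $t$ be the least possible size of $J$.

\begin{claim}\label{nofree}
No inclusion-minimal trap of size at most $t$, in any position, has a free starter.
\end{claim}

\begin{proof}
Let $y$ be a free starter of such a trap $J$, and swap it with its neighbor $x\in V$. By Lemma~\ref{swap}, $x$ is not movable and we obtain a position. A set $J'\subseteq J-y$ is a trap in the new position exactly when $J'+y$ was a trap in the old one. So $J-y$ is now an inclusion-minimal trap. The vertex $x$ has a neighbor in $J-y$. If the new position is illegal, this neighbor is a free starter by $(\dagger)$. In either case we have a counterexample of size less than $t$.
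\end{proof}

So all counterexamples of size $t$ are legal. Choose one with the fewest soft obstructions in $B$, and let $y$ be a starter. Since $y$ is not free, Lemma~\ref{ind} shows that $b\ge2$ and that $B-y$ contains a soft obstruction $H_0$. This is a component of $B$. Deleting any vertex from $H_0$ leaves components of order $1$ or $2b-1$, and these orders are not divisible by $b$. So all vertices of $H_0$ are free, and hence open to $V$.

Choose $z_0\in H_0$ with at least three neighbors in $H_0$. For $i=0,1,\dots$, swap $z_i$ with its neighbor $x_i$ in $V$. Stop if the resulting position is legal. Otherwise, let $H_{i+1}$ be the hard obstruction given by $(\dagger)$, and let $z_{i+1}$ be a neighbor of $x_i$ in $H_{i+1}$.

\emph{The set $J$ remains an inclusion-minimal trap.} Suppose that this holds before $z_i$ is swapped. By Claim~\ref{nofree}, $H_i$ is disjoint from $J$, so $z_i$ has no neighbor in $J$. Suppose that $x_i\in X(J)$. It is not movable, so it has a neighbor $y'\in J$ other than the vertex used to peel it. Then $J-y'$ still peels $x_i$, and so $J-y'+z_i$ is a trap. An inclusion-minimal trap inside it must contain the free starter $z_i$, contrary to Claim~\ref{nofree}. Hence $x_i\notin X(J)$. As $P(J)=J$, the vertex $x_i$ has no neighbor in $J$. The swap therefore does not affect the peeling of any subset of $J$.

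\emph{The process stops.} We show by induction on $i\ge1$ that the graphs $H_i-x_{i-1}$ are distinct components of the original set $B$, different from $H_0$. This implies that $z_i$ is not adjacent to any earlier $z_j$, so $x_i$ belongs to the original class $V$, as does $x_0$.

The graph $H_i-x_{i-1}$ is connected and its order is divisible by $b$. It is either an untouched original component or a component of some $H_j-z_j$ with $j<i$. Divisibility excludes $j=0$. For $j\ge1$, the vertex $x_{j-1}$ has degree $b-1$ in $H_j-z_j$, so it would have to be adjacent to $x_{i-1}$. This is impossible, since both come from the original independent set $V$.

We thus reach a legal counterexample of size $t$, with a new set $B'$. Let $x$ be the last vertex that entered it. The neighbors of $z_0$ in $H_0$ are pairwise nonadjacent. Hence, by Lemma~\ref{swap} in the original position, $x$ is adjacent to at most one of them. Let $v$ be one that is not adjacent to $x$. It now has two neighbors in $V$, so it lies in no obstruction.

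If the component of $v$ in $B'$ avoids $x$, then it is a component of both $H_0-z_0$ and $B'-y$. Lemma~\ref{ind} then shows that $y$ is free, contrary to Claim~\ref{nofree}. Otherwise the component of $x$ is not an obstruction. Every other component of $B'$ is an original component or a proper subgraph of some $H_i$. So $B'$ has fewer soft obstructions than $B$, contrary to our choice.
\end{proof}

\section{Proof of Lemma \ref{twin}}\label{s5}

\subsection{Counting against one class}

Let $W$ be a leaf of a tree in a legal position. In this section, ``$J$ peels $w$'' means $w\in X_W(J)$. For an independent set $J\subseteq B$ and $w\in W$, put $q(J,w)=1$ if $J$ peels $w$, and $q(J,w)=d(w,J)/2$ otherwise. Each vertex of $J\setminus P_W(J)$ has at least two unpeeled neighbors in $W$. So Lemma~\ref{peel} gives
\begin{equation}\label{count}
|J|\le\sum_{w\in W}q(J,w).
\end{equation}
Let $p(0)=0$ and $p(d)=\max\{1,d/2\}$ for $d\ge1$. Then $q(J,w)\le p(d(w,J))$. For integers $d\ge 0$ we have $p(d)\le d$ and $p(d)\le (d+1)/2$, and $p(d)\le d-1$ when $d\ge2$. Consequently,
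\begin{equation}\label{conv}
d_1+\dots+d_j\le j+1\quad\Longrightarrow\quad p(d_1)+\dots+p(d_j)\le j .
\end{equation}

Fix a proper $b$-coloring of $B$, and delete the high vertices from its classes. We call the resulting sets $Y_1,\dots,Y_b$ the \emph{rows}. By Corollary~\ref{exch}(c), exchanging a row with $W$ gives a legal position.

\begin{claim}\label{rows}
Suppose that no such exchange decreases the number of high vertices in $W$. Then every $y\in B$ with a high neighbor in $W$ has $d(y,W)\ge2$, and
\[
2\le\sum_{w\in W\ \text{high or movable}}\bigl(d(w,B)-2b\bigr).
\]
\end{claim}

\begin{proof}
No row peels a high vertex, which gives the first assertion. Let each $w\in W$ pay $\sum_i q(Y_i,w)$. In addition, for each high neighbor in $B$, let it pay $1/2$ if $w$ is movable and $1$ otherwise. The unique neighbor in $W$ of a vertex of $B$ is never movable. So each high vertex of $B$ receives at least $1$, and by \eqref{count} the total payment is at least $|B|\ge b|W|+1$.

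A high or movable vertex pays $d(w,B)/2$. A non-movable low vertex has $d(w,B)\le b$, so it pays at most $b$. A non-movable normal vertex has no high neighbor and has $d(w,B)\le b+1$, so it pays at most $b$ by \eqref{conv}.
\end{proof}

Suppose that $a=1$. Let $W$ be the root of a legal position with the fewest high vertices in the root. No vertex is movable. By the first assertion of Claim~\ref{rows}, a high $w\in W$ has $d(w)\le2k-2=2b$. This contradicts the second assertion. Hence $a\ge2$.

\subsection{Degrees in a minimal position}

Fix a minimal position and a good vertex $w_0\in W$. Let $\cF$ be the set of positions obtainable from it by moves. In each of them $W$ is a leaf of some tree. The $c$ classes of $\cD\cup\{U\}$ other than $W$ are the \emph{columns}. Put
\[
\rho(v)=d(v)-(a-c-1),\qquad \kappa=b+c+1 .
\]
Then $\rho(v)+\rho(v')\le2\kappa$ on every edge, and $v$ is high exactly when $\rho(v)>\kappa$.

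For a column $V$, let $\delta_V(v)=d(v,V)$, except that $\delta_U(v)=d(v,U)+1$ if $v$ is adjacent to a guard of $U$ other than $w_0$. Let $u(v)$ be the number of columns with $\delta_V(v)=1$. Below, sums over $V$ run over the columns.

All vertices of $B\cup W$ have a neighbor in every outer class. By Corollary~\ref{exch}(b), a vertex of $B$ adjacent to a guard of $U$ other than $w_0$ has two neighbors in some outer class. Hence, for $w\in W$ and $y\in B$,
\begin{align}
\rho(w)&\ge d(w,B)+\sum_V d(w,V),\label{degw}\\
\rho(y)&\ge d(y,B)+d(y,W)+\sum_V\delta_V(y)\ \ge\ d(y,B)+d(y,W)+2c-u(y).\label{degy}
\end{align}

Call $y\in B$ \emph{blocked} if it is adjacent to $w_0$ and $\delta_U(y)=1$. A vertex $y\in B$ is open to a column $V$ exactly when $\delta_V(y)=1$, except that a blocked vertex is not open to $U$. Since $w_0$ is movable, each of its neighbors $y\in B$ has $d(y,W)\ge2$.

Let $L$ be the set of tight neighbors of $w_0$. These are blocked and have $\rho=2c+1$. By \eqref{degy},
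\begin{equation}\label{inL}
\text{if $y$ is blocked, $u(y)=1$ and $\rho(y)\le2c+1$, then $y\in L$.}
\end{equation}
If $L\neq\emptyset$, then $\rho(w_0)\le 2b+1$. So always $|L|\le2b+1$. Our goal is a position in $\cF$ in which $|L|=2b+1$ and two vertices of $W$ are adjacent to all of $L$. One of the two is then $w_0$.

\subsection{The range $c\le b$}\label{small}

Choose a position in $\cF$ with the fewest high vertices in $W$, and then with the fewest edges between these vertices and $B$. Let $I$ be the set of high $w\in W$ with $\rho(w)\le2b+c$. Claim~\ref{rows} applies to every position in $\cF$ with this same set $W$. In any such position, a neighbor $y\in B$ of a high $w\in W$ has $\rho(y)\ge c+2$, and so $w\in I$.

Exchange the random set $Y\subseteq B$ of Lemma~\ref{random} with a column $V$. This is a move, so it does not decrease $e(I,B)$. All vertices of $Y$ that are open to $V$ leave $B$, and only vertices of $V$ enter it. Taking expectations, we obtain
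\[
\sum_{y\text{ open to }V}\frac{d(y,I)}{d(y,B)+1}\le e(I,V).
\]
Let $\lambda(y)$ be the number of columns to which $y$ is open, divided by $d(y,B)+1$. Summing over the columns and using \eqref{degw} gives
\begin{equation}\label{drift}
\sum_{w\in I}g(w)\le0,\qquad\text{where}\quad g(w)=\sum_{y\in N(w)\cap B}\lambda(y)+d(w,B)-\rho(w).
\end{equation}

\begin{claim}\label{gbound}
Let $w\in I$, $d=d(w,B)$ and $f=d(w,L)$. Then $g(w)\ge 2(d-2b)-\frac{2f}{2b+1}$, and the inequality is strict if $0<f<2b+1$.
\end{claim}

\begin{proof}
Write $\rho(w)=2b+r$, so that $r\le c\le b$. If $r\le0$, then $d\le2b$ and $g(w)\ge d-2b\ge2(d-2b)$.

Let $r\ge1$. Each $y\in N(w)\cap B$ has $\rho(y)\le2c+2-r$ and $d(y,W)\ge2$. By \eqref{degy}, $u(y)\ge d(y,B)+r$. If $r\ge2$, then $\lambda(y)\ge1$, and so $g(w)\ge2d-2b-r\ge2(d-2b)$.

If $r=1$, then $\lambda(y)\ge1/2$ unless $y$ is blocked and $u(y)=1$. In that case $y\in L$ by \eqref{inL}. So $g(w)\ge(d-f)/2+d-2b-1$. Using $d\le2b+1$, we get
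\[
g(w)-2(d-2b)+\frac{2f}{2b+1}\ \ge\ \Bigl(b-\frac32\Bigr)\Bigl(1-\frac f{2b+1}\Bigr).
\]
Since $w$ is high, $2b+1>\kappa$, and so $b>c\ge1$. The claim follows.
\end{proof}

By \eqref{drift} and Claim~\ref{gbound},
\begin{equation}\label{highsum}
\sum_{w\in I}\bigl(d(w,B)-2b\bigr)\le\frac{e(I,L)}{2b+1}\le\frac{2|L|}{2b+1}\le2 .
\end{equation}

Suppose that $c<b$. Every non-high $w\in W$ has $d(w,B)\le\kappa\le2b$. So Claim~\ref{rows} forces equality throughout \eqref{highsum}. Thus $|L|=2b+1$, $e(I,L)=2|L|$, and $d(w,L)\in\{0,2b+1\}$ for each $w\in I$. Two vertices of $W$ are therefore adjacent to all of $L$. This proves Lemma~\ref{twin} when $c<b$.

Suppose that $c=b$. Then the vertices of $L$ are normal, so $e(I,L)=0$ and the sum in \eqref{highsum} is at most $0$. By Claim~\ref{rows}, there are two non-high vertices $w_1,w_2\in W$ with $d(w_i,B)=2b+1=\kappa$. They are normal, and they are good by \eqref{degw}. We use them in the next subsection.

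\subsection{The range $c\ge b$}

If $c>b$, let $\cF'=\cF$. If $c=b$, let $\cF'$ consist of the positions in $\cF$ in which $w_1$ and $w_2$ are good vertices of $W$. Choose a position in $\cF'$ with the most high vertices in the columns, and then with the most high vertices in $W$.

If a high $y\in B$ is open to a column or has $d(y,W)=1$, we can exchange $\{y\}$ with that class. This is a move, since the vertex entering $B$ is low. It stays in $\cF'$, since $y$ has no normal neighbor. By our choice, no such $y$ exists. So \eqref{degy} and \eqref{inL} give
\begin{equation}\label{highy}
\text{every high $y\in B$ has $d(y,W)\ge2$, and either $\rho(y)\ge2c+2$ or $y\in L$.}
\end{equation}

Suppose that a row peels a high vertex $w\in W$. Exchanging this row with $W$ stays in $\cF'$, puts $w$ into $B$, and leaves the columns unchanged. So $w$ is not open to any column in the new position. As $w$ is not adjacent to $w_0$, applying \eqref{degy} there gives
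\begin{equation}\label{highw}
\delta_V(w)\ge2\ \text{ for every column }V,\qquad d(w,B)+\sum_V\delta_V(w)\le\rho(w).
\end{equation}

For each column $V$ separately, exchange the random set $Y$ of Lemma~\ref{random} with $V$. Write $X_V=X_V(Y)$ and $P_V=P_V(Y)$, and define
\[
J_V=X_V\cup\{y\in Y\setminus P_V:\ d(y,W)=1,\ d(y,X_V)=0\}.
\]
This is an independent subset of the new set $B$, in a position of $\cF$ with the same set $W$. So \eqref{count} applies to $J_V$. All other notation continues to refer to the chosen position. For $w\in W$ we have
\begin{equation}\label{colcost}
q(J_V,w)\le p(d(w,V)),\qquad\text{and}\quad q(J_V,w)\le d(w,V)/2\ \text{ if $J_V$ does not peel $w$.}
\end{equation}
This is clear if $w$ has no neighbor in $J_V\setminus X_V$. If it has one, then $w$ is the only neighbor in $W$ of that vertex. So $J_V$ peels $w$. Also $w$ is not movable, so $d(w,V)\ge1$.

A good vertex is peeled by no row and no $J_V$. Indeed, it remains good after an exchange with a column $V\ne U$, and it has no neighbor in $J_U$.

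Let $h(w)$ be the number of high neighbors of $w$ in $B$. Let $w$ \emph{pay}
\[
\sum_{i=1}^b q(Y_i,w)+\sum_V q(J_V,w),
\]
and in addition $(b+c)/\rho(w)$ to each of these $h(w)$ neighbors. The \emph{slack} $\sigma(w)$ is $b+c$ minus the expected payment of $w$.

\begin{claim}\label{slack}
Every $w\in W$ has $\sigma(w)\ge0$.
\end{claim}

\begin{proof}
If $h(w)>0$, then $w$ is low, so $(b+c)/\rho(w)\ge1$. By \eqref{colcost}, $w$ pays at most $1$ for each non-high neighbor in $B$ and each neighbor in a column. So it pays at most $(b+c)/\rho(w)$ for each edge counted in \eqref{degw}. If $h(w)=0$ and $w$ is not high, apply \eqref{conv} to the $b+c$ rows and columns, using \eqref{degw} and \eqref{colcost}.

Now let $w$ be high. Suppose first that $\rho(w)>2b+c$. Each neighbor $v$ of $w$ in a row or in some $J_V$ has $\rho(v)\le c+1$. By \eqref{degy}, applied in a position where $v\in B$, we get $d(v,W)=1$. So each of the $b+c$ terms of the payment is $0$ or $1$.

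Suppose next that $\rho(w)\le2b+c$. If no row peels $w$, it pays at most
\[
\frac{d(w,B)}2+\sum_V\frac{d(w,V)+1}2\le\frac{\rho(w)+c}2\le b+c.
\]
If some row peels $w$, then by \eqref{highw} it pays at most
\[
\frac{d(w,B)+b}2+\sum_V\frac{\delta_V(w)}2\le\frac{\rho(w)+b}2\le b+c.\qedhere
\]
\end{proof}

The \emph{score} of a high $y\in B$ is the total amount paid to it. The score of any other $y\in B$ is $1+\sum_V\mathbb P(y\in P_V\cup J_V)$. The \emph{loss} $\ell(y)$ is the amount by which the score falls short of $(b+c)/b$, or $0$ if it does not.

Since $|J_V|=|P_V|+|J_V\cap B|$, inequality \eqref{count} shows that the total score is at most the total expected payment. As $|B|\ge bs+1$ and $|W|=s$, this gives
\begin{equation}\label{balance}
\sum_{y\in B}\ell(y)\ \ge\ \frac{b+c}{b}+\sum_{w\in W}\sigma(w).
\end{equation}

\begin{claim}\label{loss}
If $\ell(y)>0$, then $y$ is blocked, and one of the following holds.
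\begin{enumerate}[label=\rm(\roman*)]
\item $c=b$, $y$ is normal, and $\ell(y)\le1$, with equality only if $y\in L$.
\item $c>b$, $y$ is normal, and $\ell(y)\le1/b$.
\item $c>b$, $y$ is high, $y\in L$, and $\ell(y)\le\frac{b+c}{b(2b+1)}$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $y$ be high. By \eqref{highy}, it has at least two neighbors in $W$. If $y\notin L$, they have $\rho\le2b$, so there is no loss. If $y\in L$, then $c>b$ and they have $\rho\le2b+1$, which gives (iii).

Now let $y$ be non-high. Call a column $V$ \emph{crowded} if $\delta_V(y)\ge2$ and $\delta_V(y)+d(y,W)\ge4$. Let $j$ be the number of crowded columns.

If $y\in Y$ and $V$ is not crowded, then $y\in P_V\cup J_V$, unless $V=U$ and $y$ is blocked. This is clear when $\delta_V(y)=1$. Otherwise $\delta_V(y)=2$ and $d(y,W)=1$. If $y\notin P_V\cup J_V$, then $y$ has one neighbor in $X_V$ and one in $V\setminus X_V$. It is then adjacent to no guard of $V$, so it would have been used.

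If $j\ge1$ or $y$ is blocked, then \eqref{degy} gives
\begin{equation}\label{crowd}
\rho(y)\ge d(y,B)+c+j+2 .
\end{equation}
In that case $d(y,B)+1\le b-j$. So in every case $j<b$ and $\mathbb P(y\in Y)\ge1/(b-j)$.

If $y$ is not blocked, its score is at least $1+\frac{c-j}{b-j}\ge1+\frac cb$, because $c\ge b$. If $y$ is blocked and low, then \eqref{crowd} gives $d(y,B)+1\le b-j-1$. Its score is then at least $1+\frac{c-j-1}{b-j-1}\ge1+\frac cb$.

Finally, if $y$ is blocked and normal, its score is at least $1+\frac{c-j-1}{b-j}$. For $c>b$ this is at least $1+\frac{c-1}b$, which gives (ii). For $c=b$ the loss is at most $1/(b-j)$. It can equal $1$ only if $j=b-1$. Then $u(y)=1$, and $y\in L$ by \eqref{inL}.
\end{proof}

\begin{claim}\label{partner}
Let $y$ be blocked and isolated in $B$, with $N(y)\cap W=\{w_0,w'\}$. Then neither a row nor $J_U$ peels $w'$. If $y$ is normal, then $\sigma(w_0)>0$ and $\sigma(w')>0$.
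\end{claim}

\begin{proof}
The vertex $y$ stays in $B$ in the exchange with $U$, since it is adjacent to the guard $w_0$. By Corollary~\ref{exch}(a), its only neighbor in $U$ is not in $X_U$. So if $J$ is a row or $J=J_U$, then $J+y$ is independent. If $J$ peeled $w'$, then $J+y$ would peel the movable vertex $w_0$, contrary to Lemma~\ref{peel}.

Let $y$ be normal and $w\in\{w_0,w'\}$. Then $w$ is not high, and it is peeled neither by a row nor by $J_U$. If $h(w)=0$, it pays at most $(\rho(w)+c-1)/2<b+c$. If $h(w)>0$, it pays only $1/2<(b+c)/\rho(w)$ for the edge to $y$, so the estimate in Claim~\ref{slack} is strict.
\end{proof}

By \eqref{balance}, some vertex has positive loss. We finish by considering three cases.

\medskip\noindent\textbf{Case 1.} $c=b$.

By Claim~\ref{loss}, $w_0$ has a normal neighbor, so $\rho(w_0)\le2b+1$. Hence the left side of \eqref{balance} is at most $2b+1$. The good normal vertices $w_1,w_2$ each pay at most $(2b+1)/2$, so each has slack at least $b-\frac12$. Hence the right side is at least $2b+1$.

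Equality therefore holds. It follows that $|L|=2b+1$, and that only $w_1$ and $w_2$ have positive slack. By Claim~\ref{partner}, the two neighbors in $W$ of every $y\in L$ are $w_1$ and $w_2$, as required.

\medskip\noindent\textbf{Case 2.} $c>b$ and $h(w_0)=0$.

There is a normal blocked vertex $y$, so $\rho(w_0)\le\kappa$. The total loss is at most $\kappa/b$, and so \eqref{balance} gives $\sum_w\sigma(w)\le1/b$. On the other hand, $w_0$ is good, so $\sigma(w_0)\ge\kappa/2-1\ge b$. Thus $b=1$ and all other slacks vanish.

Now $\rho(y)=c+2$, so \eqref{degy} gives $d(y,B)=0$ and $d(y,W)=2$. By Claim~\ref{partner}, the other neighbor of $y$ in $W$ has positive slack. So this case cannot occur.

\medskip\noindent\textbf{Case 3.} $c>b$ and $h(w_0)>0$.

By \eqref{highy}, $\rho(w_0)\le2b+1$. Since $b+c\ge2b+1$, every loss is at most $\frac{b+c}{b(2b+1)}$. So \eqref{balance} holds with equality: all slacks vanish, and $w_0$ has $2b+1$ neighbors in $B$, each with exactly this loss. Since $w_0$ pays only $1/2$ for a non-high neighbor and $\sigma(w_0)=0$, all these neighbors are high. Hence $|L|=2b+1$.

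Take $y\in L$, and let $w'$ be its other neighbor in $W$. The value of $\ell(y)$ forces $\rho(w')=2b+1$. Since $\sigma(w')=0$, the vertex $w'$ has $2b+1$ neighbors in $B$ and the columns, and it pays $(b+c)/(2b+1)\ge1$ for each of them.

By Claim~\ref{partner} and \eqref{colcost}, $w'$ would pay at most $1/2$ for a non-high neighbor in $B$ or a neighbor in $U$. So it has no such neighbor. Thus $w'$ is good and is never peeled. By \eqref{colcost} again, it has no neighbor in any column.

So $w'$ has $2b+1$ high neighbors in $B$, each with $\rho\le2c+1$. By \eqref{highy}, they all lie in $L$. Hence $w_0$ and $w'$ are both adjacent to all of $L$. This completes the proof of Lemma~\ref{twin}.\qed

\section{Concluding remarks}\label{s6}

\subsection{Disconnected graphs}

Kierstead and Kostochka \cite{KKnear} showed that Conjecture~\ref{CLW} is equivalent to a more detailed conjecture on disconnected graphs, which therefore also holds. For $k\ge6$ it states the following. If a $k$-colorable graph of maximum degree $k$ has no equitable $k$-coloring, then $k$ is odd and the vertex set splits into one copy of $K_{k,k}$ and copies of $K_k$.

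\subsection{Algorithmic aspects}

For connected graphs with $\theta\le2k$, Theorem~\ref{main} decides equitable $k$-colorability at once. Together with the argument of Lemma~\ref{ind}, it also decides every disconnected instance, except when a soft obstruction is present and all components have order divisible by $k$. We have not extended the decision algorithm of \cite{CLSW} to that remaining case.

Our proof uses the induction hypothesis repeatedly and does not give a polynomial-time construction of the coloring. In particular, it does not settle the conjecture of Kierstead, Kostochka, Mydlarz and Szemer\'edi \cite{KKMS} that such a construction exists when $\theta(G)<2k$.

\begin{thebibliography}{99}
\bibitem{BM} B. Bollob\'as and B. Manvel. Optimal vertex partitions. \emph{Bull. London Math. Soc.} 11 (1979), 113--116.
\bibitem{Brooks} R. L. Brooks. On colouring the nodes of a network. \emph{Proc. Cambridge Philos. Soc.} 37 (1941), 194--197.
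\bibitem{Catlin} P. A. Catlin. Brooks' graph-coloring theorem and the independence number. \emph{J. Combin. Theory Ser. B} 27 (1979), 42--48.
\bibitem{CLW} B.-L. Chen, K.-W. Lih and P.-L. Wu. Equitable coloring and the maximum degree. \emph{European J. Combin.} 15 (1994), 443--447.
\bibitem{CLSW} Y. Cheng, Z. Li, W. Sun and G. Wang. A step toward Chen-Lih-Wu conjecture. arXiv:2511.03957, 2025.
\bibitem{DeB} L. DeBiasio. A shortcut to the Hajnal--Szemer\'edi theorem. arXiv:2612.15724, 2026.
\bibitem{HS} A. Hajnal and E. Szemer\'edi. Proof of a conjecture of P. Erd\H{o}s. In \emph{Combinatorial Theory and Its Applications II}, North-Holland, 1970, 601--623.
\bibitem{KKshort} H. A. Kierstead and A. V. Kostochka. A short proof of the Hajnal--Szemer\'edi theorem on equitable colouring. \emph{Combin. Probab. Comput.} 17 (2008), 265--270.
\bibitem{KKore} H. A. Kierstead and A. V. Kostochka. An Ore-type theorem on equitable coloring. \emph{J. Combin. Theory Ser. B} 98 (2008), 226--234.
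\bibitem{KKnear} H. A. Kierstead and A. V. Kostochka. Equitable versus nearly equitable coloring and the Chen--Lih--Wu conjecture. \emph{Combinatorica} 30 (2010), 201--216.
\bibitem{KK4} H. A. Kierstead and A. V. Kostochka. Every 4-colorable graph with maximum degree 4 has an equitable 4-coloring. \emph{J. Graph Theory} 71 (2012), 31--48.
\bibitem{KK15} H. A. Kierstead and A. V. Kostochka. A refinement of a result of Corr\'adi and Hajnal. \emph{Combinatorica} 35 (2015), 497--512.
\bibitem{KKMS} H. A. Kierstead, A. V. Kostochka, M. Mydlarz and E. Szemer\'edi. A fast algorithm for equitable coloring. \emph{Combinatorica} 30 (2010), 217--224.
\bibitem{KKX} H. A. Kierstead, A. Kostochka and Z. Xiang. Results and problems on equitable coloring of graphs. In \emph{Sum(m)it280}, Bolyai Soc. Math. Stud. 32, Springer, 2026, 231--260. arXiv:2504.14711.
\bibitem{LW} K.-W. Lih and P.-L. Wu. On equitable coloring of bipartite graphs. \emph{Discrete Math.} 151 (1996), 155--160.
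\bibitem{Meyer} W. Meyer. Equitable coloring. \emph{Amer. Math. Monthly} 80 (1973), 920--922.
\end{thebibliography}

\end{document}
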